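\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
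\DeclareMathOperator{\tr}{tr}

\begin{document}

\subjclass[2020]{32W20, 32U40, 32Q15, 14J28}

\begin{abstract}
Let $\alpha$ be a nef class on a compact K\"ahler manifold $(X,\omega)$, and let $\omega_t$ be the K\"ahler form in $\alpha+t\{\omega\}$ whose volume form is proportional to a given one. We show that $\omega_t$ need not converge as $t\to 0$, even in the sense of currents. More precisely, we find a projective fourfold with a nef class for which convergence fails for every $\omega$ and every volume form, and also fails for the twisted K\"ahler--Einstein metrics. The proof is a Baire category argument. It rests on the fact that positive currents on a family of Kummer surfaces are forced to acquire divisorial components along a dense set of parameters.
\end{abstract}

\title[Non-convergence of Monge--Amp\`ere solutions in nef classes]{Kummer surfaces and the convergence problem for Monge--Amp\`ere equations in nef classes}
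\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In \cite[\S3]{Tos20}, Tosatti studies the Ricci-flat metrics on a Calabi--Yau manifold whose classes move along a segment to the boundary of the K\"ahler cone, and conjectures that they converge to a closed positive current. The underlying equations make sense on any compact K\"ahler manifold, and are considered in this generality in \cite{FGS20} and \cite[\S4]{Tos23}. Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, let $\theta$ be a smooth representative of a nef class $\alpha\in H^{1,1}(X,\RR)$, and let $\mu$ be a smooth volume form. Fix $\kappa\in\{0,1\}$. By \cite{Yau78}, for each $t>0$ there is a unique K\"ahler form $\omega_t=\theta+t\omega+dd^c\varphi_t$ such that
\begin{equation}\label{eq:MA}
\omega_t^n=c_t\,e^{\kappa\varphi_t}\mu,\qquad \sup_X\varphi_t=0,
\end{equation}
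for some constant $c_t>0$. For $\kappa=0$ this is the Calabi--Yau equation, and for $\kappa=1$ it defines a twisted K\"ahler--Einstein metric. The forms $\omega_t$, $0<t\le 1$, have bounded mass, so they have cluster points in $\alpha$ as $t\to0$. The convergence problem asks whether there is only one.

\begin{ques}\label{ques:main}
Do the forms $\omega_t$ converge in the sense of currents as $t\to 0$?
\end{ques}

A positive answer would extend Yau's theorem to the boundary of the K\"ahler cone, in the sense that $\omega$ and $\mu$ would single out a positive current in every nef class. We show that the answer is negative. Our examples are uniruled, so the conjecture for Calabi--Yau manifolds is not settled here. They show that a proof of it has to use the condition $c_1(X)=0$, and not only the equation \eqref{eq:MA}.

\subsection{The fourfolds}\label{subsec:fourfolds}
We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\langle z,x\rangle=z_1\bar x_1+z_2\bar x_2$ for $z,x\in\CC^2$. Pull-backs of cohomology classes are omitted from the notation.

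Let $\cL$ be the connected complex manifold of $2\times 4$ matrices
$$\lambda=A\cdot\big(Z,\ \mathrm{diag}(1,2)\big),$$
where $A\in \mathrm{GL}_2(\CC)$ and $Z$ lies in the Siegel upper half-space. The columns of $\lambda$ span a lattice $\Lambda$, and $T=\CC^2/\Lambda$ is an abelian surface with a primitive polarization $H$ such that $H^2=4$. We call $\lambda$ \textit{general} if $T$ has Picard number one. The remaining parameters form a countable union of proper analytic subsets of $\cL$.

We identify a hermitian form $\gamma(x)$ on $\CC^2$ with the class $\{dd^c\gamma\}\in H^{1,1}(T,\RR)$. This class is pseudo-effective if and only if $\gamma\ge0$. Let $\eta=|x|^2$ be the euclidean form. Let $p\colon F\to T$ be the blow-up of the origin, with exceptional curve $E$, and put
$$D=\eta-aE,\qquad a=(\eta\cdot\eta)^{1/2}.$$
Thus $D^2=0$ and $D\cdot\eta=a^2$.

Next, let $\pi\colon P\to T$ be the quotient of $\CC^2\times\PP^2$ by the action
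$$e\cdot(x,[z_1:z_2:w])=(x+e,[z_1:z_2:w+\langle z,e\rangle]),\qquad e\in\Lambda,$$
and let $\xi=c_1(\cO_P(1))$. Since $P$ is the projectivization of an extension of trivial bundles, $\xi$ is nef and $\xi^3=0$. Our example is
$$X=P\times_TF,\qquad \alpha=\xi+D.$$
The projective fourfold $X$ is the blow-up of $P$ along the fiber $P_0=\pi^{-1}(0)$, and we denote this blow-up by $p$ as well. For $\gamma\in H^{1,1}(F,\RR)$ we have
\begin{equation}\label{eq:vol}
(\xi+\gamma)^4=6\,\gamma\cdot\gamma.
\end{equation}
If $\lambda$ is general, then $D$ is nef (Lemma \ref{lemm:nef}). In that case $\alpha$ is nef of numerical dimension $3$, because $\alpha^4=0$ and $\alpha^3=3\xi^2D\neq0$.

\subsection{Main results}
Only a lower bound for the volume forms is needed.

\begin{theo}\label{theo:main}
For $\lambda$ in a dense $G_\delta$ subset of $\cL$, the class $\alpha$ is nef and has the following property. Let $\theta$ be a smooth representative of $\alpha$, let $\omega$ be a K\"ahler form on $X$, and let $\omega_t=\theta+t\omega+dd^c\varphi_t$, $0<t\le1$, be K\"ahler forms such that
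\begin{equation}\label{eq:lower}
\omega_t^4\geq c_0\,t\,e^{\varphi_t}\omega^4,\qquad \sup_X\varphi_t=0,
\end{equation}
for some $c_0>0$. Then $\omega_t$ does not converge in the sense of currents as $t\to0$.
\end{theo}

If $\alpha$ is a nef class of numerical dimension $\nu$, then integrating \eqref{eq:MA} gives
\begin{equation}\label{eq:ct}
c_t\,\mu(X)\geq(\alpha+t\{\omega\})^n\geq t^{n-\nu}\,\alpha^\nu\cdot\{\omega\}^{n-\nu}.
\end{equation}
So on our fourfolds the solutions of \eqref{eq:MA} satisfy \eqref{eq:lower}, for both values of $\kappa$. Taking products gives examples in higher dimension.

\begin{coro}\label{coro:all}
Let $3\le\nu<n$. There is a projective $n$-fold with a nef class of numerical dimension $\nu$ for which Question \ref{ques:main} has a negative answer for every choice of $\omega$, $\mu$ and $\kappa$.
\end{coro}

\begin{proof}
Take $X\times\PP^{\nu-3}\times\PP^{n-1-\nu}$ with the class $\alpha+\{h_1\}$. Here $(X,\alpha)$ is as in Theorem \ref{theo:main}, and $h_1,h_2$ are the Fubini--Study forms of the two projective spaces. A K\"ahler class on the product has the form $\{\omega+b_1h_1+b_2h_2\}$, with $\omega$ K\"ahler on $X$ and $b_i>0$. Averaging the solution of \eqref{eq:MA} under the two unitary groups gives
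$$\omega_t'+(1+b_1t)h_1+b_2t\,h_2,$$
where $\omega_t'\in\alpha+t\{\omega\}$ is a K\"ahler form on $X$. The normalized potential of $\omega'_t$ differs from the average of $\varphi_t$ by a uniformly bounded function. By \eqref{eq:ct} and the concavity of $\log\det$, the forms $\omega_t'$ satisfy \eqref{eq:lower}. Hence they do not converge, and neither do the solutions.
\end{proof}

\subsection{Comparison with known results}
Question \ref{ques:main} has a positive answer when $\alpha$ is big \cite{BEGZ10}. For Ricci-flat metrics, convergence also holds when $\alpha$ is the pull-back of a K\"ahler class by a fibration \cite{Tos10}. It is automatic when $\alpha$ contains only one closed positive current. This is the case for many irrational classes on K3 surfaces and hyperk\"ahler manifolds \cite{Can01,FT23,SSV23}, although not for all of them \cite{FO26}. For an arbitrary nef class, the uniform estimate of Fu--Guo--Song \cite{FGS20} shows that every cluster point of $\omega_t$ has minimal singularities. In particular, the cluster points in our examples have potentials that differ by bounded functions, and they cannot be told apart by Lelong numbers or multiplier ideals.

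It is known that the limit can depend on the path: at a rational boundary point of the ample cone of a K3 surface, different tangential approaches produce different currents \cite{FT23}. In Theorem \ref{theo:main} the path is a straight segment, and no choice of K\"ahler direction restores convergence.

Several ingredients of the construction have appeared elsewhere. The bundle $P$ is a higher-dimensional version of Serre's example, used in \cite[Example 1.7]{DPS94} to give a nef class with no smooth semi-positive representative. Pell's equation enters through the negative curves on blown-up abelian surfaces found by Bauer--Szemberg \cite[Appendix]{Bau98}, and Lemma \ref{lemm:nef} is a variant of an argument of Steffens \cite{Ste98}. Lesieutre \cite{Les14} used Weyl groups to construct a class which is nef on the very general member of a family of surfaces and not nef on countably many special members. Our class $D$ behaves in the same way, and we study the effect of the special members on the currents on nearby general ones.

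Our classes are transcendental, and we do not know the answer to the following.

\begin{ques}
Can convergence fail when $\alpha$ is the first Chern class of a nef line bundle?
\end{ques}

\section{The proof}

\subsection{Strategy of the proof}
We push $\omega_t$ forward to $P$ and average its potential over $T$. The result is a function on $\PP^2$, and we show that these functions do not converge.

There are two steps. First, consider currents on $P$ in classes $\xi+\beta_j$ that satisfy a lower bound like \eqref{eq:lower}. Suppose that the hermitian forms $\beta_j$ tend to a positive multiple of
$$\beta^y=|\langle x,y\rangle|^2,$$
where $y\in\CC^2$ is a unit vector. Then any limit of the averaged potentials descends along the projection to the line $\PP^1$ with coordinates $[z_1:z_2]$. Moreover, the resulting measure on $\PP^1$ has too much mass near the point $[y]$. This is Proposition \ref{prop:mass}.

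The push-forward of $\alpha$ is $\xi+\eta$, and $\eta$ is far from having rank one. However, for each $y$ there is a dense set of parameters at which a reflection takes $D$ to a multiple of $\beta^y$. In the second step we let general parameters approach such a point, with $t$ fixed. Flops of Kummer surfaces force the limit current to contain a large divisor, and after subtracting this divisor we are in the situation of the first step. By Baire's theorem, there are parameters for which every direction $y$ is seen at arbitrarily small values of $t$. A limit of $\omega_t$ would then give a measure on $\PP^1$ with too much mass near every point.

\subsection{Potentials and their averages}\label{subsec:potentials}
For a closed positive $(1,1)$-current $S$, we denote by $S_\ac$ its absolutely continuous part. For a psh function $\Phi$ on an open subset of $\CC^n$, we denote by $\Hess\Phi$ the absolutely continuous part of the matrix of measures $(\Phi_{i\bar j})$. If $u\in L^1_\loc$, then $\det\Hess\Phi\ge e^u$ holds almost everywhere if and only if
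$$\tfrac1n\tr\big(B\,(\Phi_{i\bar j})\big)\geq e^{u/n}$$
holds in the sense of distributions for all constant positive definite $B$ with $\det B=1$. Consequently, this inequality is preserved under $L^1_\loc$ limits and under averages of pairs $(\Phi,u)$. We will also use Boucksom's inequality \cite[Theorem 4.1]{Bou02}: a closed positive current $S$ in a nef class on a compact K\"ahler $n$-fold satisfies
\begin{equation}\label{eq:boucksom}
\int S_\ac^n\le\{S\}^n.
\end{equation}

The function $v=w-\langle z,x\rangle$ is $\Lambda$-invariant, so $(x,[z:v])$ identifies $P$ with $T\times\PP^2$ as a smooth manifold. Let $\ell=\log(|z|^2+|v|^2)$, and let $\FS=dd^c\ell$ on $\PP^2$. Let $\mu_0$ be the product of the Haar probability measure on $T$ with $\FS^2$. For $u\in L^1(P)$, we write $\bar u\in L^1(\PP^2)$ for its average over $T$.

A closed positive current $S\in\xi+\gamma$ on $P$ is given by a psh function
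$$\Phi_S=\gamma(x)+\ell+\varphi_S\qquad\text{on }\CC^2\times(\CC^3\setminus0),$$
where $\varphi_S$ is a function on $P$, normalized by $\int\varphi_S\,\mu_0=0$. The average $\bar\varphi_S$ lies in the set $\cP$ of $\FS$-psh functions of mean zero on $\PP^2$. We give $\cP$ the $L^1$ distance, for which it is compact.

For $t,c>0$, let $\cC_\lambda(t,c)$ be the set of closed positive currents $S\in\xi+(1+t)\eta$ on $P$ such that
\begin{enumerate}
\item the Lelong number of $S$ is at least $a$ at every point of $P_0$, and
\item $S_\ac^4\geq 12a^2c\,t\,e^{2\varphi_S}\mu_0$.
\end{enumerate}

\begin{lemm}\label{lemm:compact}
Let $\lambda_j\to\lambda$ and $S_j\in\cC_{\lambda_j}(t,c)$. After passing to a subsequence, there is $S\in\cC_\lambda(t,c)$ such that $\Phi_{S_j}\to\Phi_S$ in $L^1_\loc$ and $\bar\varphi_{S_j}\to\bar\varphi_S$ in $\cP$.
\end{lemm}

\begin{proof}
On $\CC^2\times\PP^2$, the functions $\varphi_{S_j}-\sup\varphi_{S_j}$ are psh with respect to one fixed smooth form. They are non-positive, and by periodicity they attain the value $0$ in a fixed compact set. So a subsequence converges in $L^1_\loc$, and the means converge as well. Condition (1) passes to the limit by the upper semicontinuity of Lelong numbers, and (2) does so by the discussion above.
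\end{proof}

We now describe the limits that will occur. Given a unit vector $y\in\CC^2$, choose unitary coordinates $(z_1,z_2)$ in which $y=(0,1)$. For $r>0$, put
$$B(y,r)=\{|z_1|\le r|z_2|\},$$
which we regard as a subset of $\PP^1$ or of $\PP^2$. For $\varphi\in\cP$, let $\varphi^y$ be the average of $\varphi$ under the rotations of $z_1$ and of $z_2$. Let $\cM(y,c)$ be the set of $\varphi\in\cP$ such that $\psi=\ell+\varphi$ depends only on $z$, and the probability measure $\sigma=dd^c\psi$ on $\PP^1$ satisfies
\begin{equation}\label{eq:M}
\sigma\big(B(y,r)\big)^2\geq c\int_{B(y,r)}e^{2\varphi^y}\FS^2\qquad\text{for all }r>0.
\end{equation}

\begin{lemm}\label{lemm:M}
Fix $c>0$. The condition $\varphi\in\cM(y,c)$ is closed in $(y,\varphi)$, and no $\varphi\in\cP$ satisfies it for all $y$.
\end{lemm}

\begin{proof}
Independence of $v$ is a closed condition. As functions of $(y,\varphi)$, the left-hand side of \eqref{eq:M} is upper semicontinuous because the disc is closed, and the right-hand side is continuous because the elements of $\cP$ are uniformly bounded above. This proves the first claim.

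Suppose that $\ell+\varphi=\psi(z)$. For almost every $y$, we have $\psi(y)>-\infty$ and $\sigma(B(y,r))=O(r^2)$ as $r\to0$. The sub-mean value inequality in $z_1$ gives
$$\varphi^y\geq\psi(y)+\log|z_2|^2-\ell.$$
So for small $r$, the right-hand side of \eqref{eq:M} is at least a positive multiple of $r^2$, while the left-hand side is $O(r^4)$.
\end{proof}

The next proposition is the first step of the strategy. Its proof is independent of the rest of this section, and is given in \S\ref{section:mass}.

\begin{prop}\label{prop:mass}
Fix $\lambda$. Let $\beta_j$ be positive definite hermitian forms converging to $b\beta^y$, where $b>0$. Let $S_j\in\xi+\beta_j$ be closed positive currents on $P$ such that
$$(S_j)_\ac^4\geq c_j\,(\xi+\beta_j)^4\,e^{2u_j}\mu_0,$$
where $c_j\to c>0$, and $u_j\in L^1(P)$ satisfies $\bar u_j=\bar\varphi_{S_j}$. Then every cluster point of $\bar\varphi_{S_j}$ lies in $\cM(y,c)$.
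\end{prop}

\subsection{General and special parameters}

\begin{lemm}\label{lemm:nef}
If $\lambda$ is general, then $D$ is nef.
\end{lemm}

\begin{proof}
Let $C\subset T$ be an irreducible curve, with class $kH$ and multiplicity $m$ at the origin. Its geometric genus is positive, so the genus formula gives $m(m-1)\le C^2=4k^2$. Since $k$ and $m$ are integers, $m\le 2k$. The Hodge index theorem gives $\eta\cdot C\geq 2ka\geq ma$. Hence $D$ is non-negative on the strict transform of $C$, and also $D\cdot E=a>0$. Since $D$ lies in the closure of the positive cone, it is nef by \cite{DP04}.
\end{proof}

Suppose that $T$ has an integral $(1,1)$-class $M$ such that $M^2=m^2-1$ for an integer $m$. Then $\rho=M-mE$ satisfies $\rho^2=-1$, and
$$s(\gamma)=\gamma+2(\gamma\cdot\rho)\rho$$
is an isometry of $H^{1,1}(F,\RR)$ of order two. We call $\lambda$ \textit{$y$-special} if $M$ and $m$ can be chosen so that $s(D)$ is a positive multiple of $\beta^y$.

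\begin{lemm}\label{lemm:dense}
For every unit vector $y$, the $y$-special parameters are dense in $\cL$.
\end{lemm}

\begin{proof}
The columns of $\lambda$ identify $H^2(T,\ZZ)$ with the fixed lattice $\wedge^2(\ZZ^4)^\vee$, of signature $(3,3)$. Replacing $\lambda$ by $A\lambda$ does not change the marked torus, and it replaces $\eta$ by $A^*\eta$. Hence every K\"ahler class close to $\eta$ is the euclidean form of a nearby parameter. In particular, we may assume that $\eta$ and $H$ are linearly independent.

Choose a rational class $\eta'\in H^2(T,\RR)$ close to $\eta$. After adding a small rational isotropic class, we may assume that $\eta'\cdot\eta'$ is not the square of a rational number. The subspace $\{H,\eta'\}^\perp$ is close to $\{H,\eta\}^\perp$, so it contains an oriented plane close to the period plane of $T$. This is the period plane of a nearby complex structure, for which both $H$ and $\eta'$ are K\"ahler. We may therefore assume that $\eta$ is rational and that $\eta\cdot\eta$ is not a square.

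By Pell's equation, there are arbitrarily large integers $k$ such that $M=k\eta$ is integral and $M^2=m^2-1$ for an integer $m>0$. Put $b=(2k\,\beta^y\cdot M)^{-1}$. Then
$$s(b\beta^y)=(\eta+b\beta^y)-\frac mkE,$$
and this class has square zero. Let $A$ be the linear map that multiplies $y$ by $\sqrt{1+b}$ and is the identity on $y^\perp$. Then $A^*\eta=\eta+b\beta^y$ and $A^*\beta^y=(1+b)\beta^y$. So the class above is the class $D$ of the parameter $A\lambda$, and $A\lambda$ is $y$-special. Finally, $A$ tends to the identity as $k\to\infty$.
\end{proof}

At a $y$-special parameter, we define the hermitian forms
$$\beta_t=p_*s(D+t\eta)=s(D)+t\,p_*s(\eta).$$
Since $s(D)\cdot s(\eta)=D\cdot\eta=a^2$, formula \eqref{eq:vol} gives
\begin{equation}\label{eq:beta}
(\xi+\beta_t)^4=12a^2t+O(t^2).
\end{equation}
In particular, $\beta_t$ is positive definite for small $t>0$.

\subsection{Limits of currents on K3 surfaces}
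Let $K$ be a K3 surface, and let $W$ be the group generated by the reflections in the integral $(1,1)$-classes of square $-2$. We recall three facts from \cite[Chapter 8]{Huy16}. The group $W$ acts properly discontinuously on the positive cone. Each orbit in this cone contains exactly one nef class. A class in this cone is nef if and only if it is non-negative on all smooth rational curves.

We also use the elementary modifications, or flops, of Burns--Rapoport \cite[\S7]{BR75}. Let $\cK\to\Delta$ be a smooth family of K3 surfaces over a disc, and let $C\subset K_0$ be a smooth rational curve that does not deform with the family. Then there are a smooth family $\cK'\to\Delta$ with the same central fiber, and an isomorphism $\cK\setminus C\simeq\cK'\setminus C$ over $\Delta$ which is the identity on $K_0\setminus C$. The two resulting identifications of $H^2(K_\tau)$ with $H^2(K_0)$ differ by the reflection $s_C$ in $C$.

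\begin{lemm}\label{lemm:K3}
Let $\cK\to\Delta$ be a smooth family of K3 surfaces and let $\tau_j\to0$, $\tau_j\ne0$. Let $\Theta_j$ be closed positive $(1,1)$-currents on $K_{\tau_j}$ with nef classes. Suppose that they converge, as currents on $\cK$, to a current $\Theta$ on $K_0$ with $\{\Theta\}^2>0$. Then there is an effective $\RR$-divisor $N$, supported on smooth rational curves, such that $\Theta\geq[N]$ and
$$w\{\Theta\}-\{\Theta-[N]\}$$
is pseudo-effective for every $w\in W$.
\end{lemm}

\begin{proof}
Suppose that $\{\Theta\}\cdot C=-k<0$ for a smooth rational curve $C$. Since $\{\Theta_j\}$ is nef, $C$ does not deform with the family. Regard the $\Theta_j$ as currents on the fibers of the flopped family $\cK'$. There, their classes converge to $s_C\{\Theta\}=\{\Theta\}-k\{C\}$. The fibers of $\cK'$ near $0$ carry a continuous family of K\"ahler forms, so the masses are bounded, and a subsequence converges to a closed positive current $\Theta'$ on $K_0$ in this class. The currents $\Theta$ and $\Theta'$ agree outside $C$. By the support theorem, $\Theta-\Theta'$ is a multiple of $[C]$, and comparing classes gives $\Theta=\Theta'+k[C]$.

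We repeat the argument with $\cK'$ and $\Theta'$. At each step, the class stays in the same $W$-orbit, and its degree with respect to a fixed K\"ahler class decreases. An orbit has only finitely many elements of bounded degree, so the process stops. We obtain $N$ such that $\Theta\ge[N]$ and $\gamma=\{\Theta-[N]\}$ is the nef class in the orbit of $\{\Theta\}$.

Now take any K\"ahler class. An element of minimal degree in the orbit is nef, since otherwise a reflection would lower its degree. So this element is $\gamma$. Hence $w\{\Theta\}-\gamma$ is non-negative on all K\"ahler classes, which on a surface means that it is pseudo-effective.
\end{proof}

\subsection{Lelong numbers at a special parameter}

\begin{prop}\label{prop:divisor}
Let $\lambda$ be $y$-special. Let $\lambda_j\to\lambda$ be general parameters, different from $\lambda$, on a holomorphic disc through $\lambda$. Suppose that $S_j\in\cC_{\lambda_j}(t,c)$ converge to $S$ as in Lemma \ref{lemm:compact}. Then for every $\delta>0$, there is a closed positive current $S'\in\xi+\beta_{t+\delta}$ such that
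$$S'_\ac\geq S_\ac\qquad\text{and}\qquad\bar\varphi_{S'}=\bar\varphi_S.$$
\end{prop}

\begin{proof}
We first descend to the abelian surfaces. Put
$$U_j(x)=\delta|x|^2+\max_{[z:w]\in\PP^2}\Big(\Phi_{S_j}(x,z,w)-\log\big(|z|^2+\delta|w-\langle z,x\rangle|^2\big)\Big).$$
For fixed $(z,w)$ with $z\neq0$, the function $\zeta=(\bar w-\langle x,z\rangle)/|z|$ is holomorphic in $x$, and
$$dd^c\log(1+\delta|\zeta|^2)\le\delta\,dd^c|\zeta|^2\le\delta\,dd^c|x|^2.$$
For $z=0$, the logarithm does not depend on $x$. So $U_j$ is an upper semicontinuous supremum of psh functions, and is psh. The function $U_j-(1+t+\delta)|x|^2$ is periodic, and its supremum is bounded independently of $j$. Condition (1) in the definition of $\cC_{\lambda_j}(t,c)$ gives $U_j\le a_j\log|x|^2+O(1)$ near $0$, where $a_j=a(\lambda_j)$. Hence
$$R_j=p^*dd^cU_j-a_j[E]$$
is a closed positive current in the class $D+(t+\delta)\eta$, which is nef by Lemma \ref{lemm:nef}. After passing to a subsequence, $U_j$ converges in $L^1_\loc$ to a psh function $U$, and locally
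\begin{equation}\label{eq:PhiU}
\Phi_S\le U+O(1).
\end{equation}

Next we pass to the Kummer surfaces. Let $\tilde p\colon\widetilde T\to T$ be the blow-up of the sixteen $2$-torsion points, and let $q\colon\widetilde T\to K$ be the quotient by the involution $\iota=-1$. These surfaces form smooth families over the disc. For a class or a current on $F$, we write $q_*$ for pull-back to $\widetilde T$ followed by push-forward. Classes on $F$ are $\iota$-invariant, so $q^*q_*\gamma=2\gamma$. Hence $q_*$ preserves nefness and doubles intersection numbers. In particular, $q_*\rho$ is an integral class of square $-2$, and the reflection in it sends $q_*\gamma$ to $q_*s(\gamma)$.

A subsequence of $q_*R_j$ converges to a current $\Theta\in q_*(D+(t+\delta)\eta)$ on the Kummer surface of $\lambda$. Let $N'$ be the divisor given by Lemma \ref{lemm:K3}, and put $N=\frac12\tilde p_*q^*N'$. We take $w$ to be the reflection in $q_*\rho$, and apply $\frac12\tilde p_*q^*$ to the pseudo-effective class in that lemma. This shows that
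$$\gamma:=\beta_{t+\delta}-(1+t)\eta+\{N\}\geq\delta\eta\geq0.$$

Away from the $2$-torsion points we have $q^*\Theta=dd^cU+\iota^*dd^cU$. Therefore
$$dd^cU+\iota^*dd^cU\geq2[N].$$
Every component of $N$ is $\iota$-invariant: otherwise it would be birational to its image in $K$, and $T$ contains no rational curves. So $dd^cU$ and $\iota^*dd^cU$ have the same generic Lelong number along each component, and this number is at least the coefficient of the component in $N$. By \eqref{eq:PhiU} and Siu's decomposition theorem \cite{Siu74}, we get $S\geq[\pi^*N]$. Thus
$$S'=S-[\pi^*N]+\pi^*dd^c\gamma$$
is a closed positive current in $\xi+\beta_{t+\delta}$ with $S'_\ac\geq S_\ac$. The difference $\varphi_{S'}-\varphi_S$ is a function on $T$ of mean zero, so $\bar\varphi_{S'}=\bar\varphi_S$.
\end{proof}

\subsection{Conclusion}
Let $G(y,c,\eps)$ be the set of $\lambda\in\cL$ for which there is $t\in(0,\eps)$ such that
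$$\dist\big(\bar\varphi_S,\cM(y,c)\big)<\eps\qquad\text{for all }S\in\cC_\lambda(t,c).$$

\begin{lemm}\label{lemm:baire}
The set $G(y,c,\eps)$ is open and dense in $\cL$.
\end{lemm}

\begin{proof}
For fixed $t$, the condition is open in $\lambda$ by Lemma \ref{lemm:compact}. So $G(y,c,\eps)$ is open.

Suppose that it is not dense. By Lemma \ref{lemm:dense}, some $y$-special parameter $\lambda$ lies outside its closure. Take a holomorphic disc through $\lambda$ and through a general parameter. All but countably many of its points are general, so it contains general points $\lambda_j\to\lambda$, with $\lambda_j\ne\lambda$ and $\lambda_j\notin G(y,c,\eps)$.

Fix $t\in(0,\eps)$. For each $j$, some current in $\cC_{\lambda_j}(t,c)$ has averaged potential at distance at least $\eps$ from $\cM(y,c)$. Let $S_t\in\cC_\lambda(t,c)$ be a subsequential limit of these currents. Then
\begin{equation}\label{eq:far}
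\dist\big(\bar\varphi_{S_t},\cM(y,c)\big)\geq\eps.
\end{equation}
Proposition \ref{prop:divisor} with $\delta=t^2$ gives $S_t'\in\xi+\beta_{t+t^2}$ with $\bar\varphi_{S'_t}=\bar\varphi_{S_t}$. By \eqref{eq:beta},
$$(S_t')_\ac^4\geq12a^2c\,t\,e^{2\varphi_{S_t}}\mu_0=\big(c+O(t)\big)\,(\xi+\beta_{t+t^2})^4\,e^{2\varphi_{S_t}}\mu_0.$$
As $t\to0$, the forms $\beta_{t+t^2}$ converge to $s(D)$, which is a positive multiple of $\beta^y$. So by Proposition \ref{prop:mass}, every cluster point of $\bar\varphi_{S_t}$ lies in $\cM(y,c)$. Since $\cP$ is compact, this contradicts \eqref{eq:far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $Y$ be a countable dense set of unit vectors. Consider the general parameters that lie in $G(y,c,\eps)$ for all $y\in Y$ and all rational $c,\eps>0$. By Lemma \ref{lemm:baire} and Baire's theorem, they form a dense $G_\delta$ subset of $\cL$. Let $\lambda$ be one of them. Then $\alpha$ is nef by Lemma \ref{lemm:nef}. Let $\omega_t$ satisfy \eqref{eq:lower}.

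Write $\{\omega\}=b\xi+\gamma$ with $b>0$ and $\gamma\in H^{1,1}(F,\RR)$. Since $\eta$ is big on $F$, for some $k>0$ there is a closed positive current $R$ on $X$ in the class $bD+k\eta-\gamma$. The closed positive current
$$\widetilde S_t=\frac{1}{1+bt}\big(\omega_t+tR+bkt^2\,dd^c\eta\big)$$
has class $\xi+D+kt\eta$. Put $S_t=p_*\widetilde S_t$. Then $p^*S_t=\widetilde S_t+a[p^{-1}(P_0)]$, so the Lelong numbers of $S_t$ along $P_0$ are at least $a$.

We claim that $S_t\in\cC_\lambda(kt,c)$ for some rational $c>0$ and all small $t$. Below, $C$ denotes constants independent of $t$. The normalizations of the potentials give $\varphi_{S_t}\le C$ and $\int_X\varphi_t\,\omega^4\geq-C$. So the function
$$f_t=(1+bt)\,p^*\varphi_{S_t}-\varphi_t$$
has integral at most $C$. Since $(1+bt)p^*S_t\geq\omega_t$, we have $dd^cf_t\geq-C\omega$, and therefore $f_t\le C$. For $bt\le1$, it follows that $2p^*\varphi_{S_t}\le\varphi_t+C$. Together with \eqref{eq:lower} and $p^*\mu_0\le C\omega^4$, this proves the claim.

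Suppose now that $\omega_t$ converges as $t\to0$. Then $S_t$ converges, and hence $\bar\varphi_{S_t}$ converges to some $\varphi\in\cP$. By the choice of $\lambda$, for each $y\in Y$ we have
$$\liminf_{t\to0}\ \dist\big(\bar\varphi_{S_t},\cM(y,c)\big)=0.$$
By the first part of Lemma \ref{lemm:M}, we get $\varphi\in\cM(y,c)$ for all $y\in Y$, and then for all $y$. This contradicts the second part of that lemma.
\end{proof}

\begin{rema}
The solutions of \eqref{eq:MA} depend continuously on $t>0$, so their set of cluster points is connected. In our examples it is therefore uncountable.
\end{rema}

\section{The mass estimate}\label{section:mass}
It remains to prove Proposition \ref{prop:mass}. The idea is that only the direction $y^\perp$ of $T$ collapses. Over this direction, the bundle splits off a trivial summand and acquires a $\CC^*$-action, and the inequality \eqref{eq:M} comes from the Duistermaat--Heckman measure of this action.

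\begin{proof}[Proof of Proposition \ref{prop:mass}]
We may assume that $\bar\varphi_{S_j}\to\varphi$. Choose unitary coordinates $(x_1,x_2)$, depending on $j$, such that
$$\beta_j=\eps_j|x_1|^2+b_j|x_2|^2,\qquad\eps_j\to0,\quad b_j\to b.$$
After passing to a subsequence and adjusting phases, they converge to coordinates in which $y=(0,1)$. We make the same unitary change in $z$, which does not affect $v=w-\langle z,x\rangle$.

\smallskip
\textit{Step 1: the limit descends to $\PP^1$.}
For $e\in\CC^2$, the map
\begin{equation}\label{eq:translation}
(x,z,w)\mapsto(x+e,\,z,\,w+\langle z,e\rangle)
\end{equation}
is holomorphic, and it preserves $z$, $v$, $dd^c\beta_j$ and $\mu_0$. Averaging over $e\in T$ shows that $\beta_j+\ell+\bar\varphi_{S_j}$ is psh in $(x,z,w)$. Put $\psi=\ell+\varphi$, a function of $(z,v)$. In the limit,
$$b|x_2|^2+\psi(z,w-\langle z,x\rangle)$$
is psh. Fix $z$ with $z_1\neq0$ and $v_0,h\in\CC$, and restrict this function to the complex line
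$$x=(-\bar h\zeta/\bar z_1,\,0),\qquad w=v_0+h\zeta,\qquad\zeta\in\CC.$$
We find that $\psi(z,v_0+2h\operatorname{Re}\zeta)$ is subharmonic in $\zeta$ or identically $-\infty$. A subharmonic function of $\operatorname{Re}\zeta$ is convex. This one grows at most logarithmically, so it is constant. Hence $\psi$ depends only on $z$.

\smallskip
\textit{Step 2: symmetrization.}
On $\CC^2\times\PP^2$, we average further under the maps
$$(x_1,x_2,z_1,z_2,w)\mapsto(\zeta_1x_1,\zeta_2x_2,\zeta_1z_1,\zeta_2z_2,w),\qquad|\zeta_1|=|\zeta_2|=1,$$
which also preserve $v$, $\beta_j$ and $\mu_0$. This replaces $\bar\varphi_{S_j}$ by functions $\phi_j\to\varphi^y$. Put $g_j=\ell+\phi_j$. Then $g_j$ depends only on $|z_1|,|z_2|,|v|$, it is convex in their logarithms, and
$$\Phi_j=\eps_j|x_1|^2+b_j|x_2|^2+g_j(z,w-z_1\bar x_1-z_2\bar x_2)$$
is psh.

We work in the chart $z_1=1$, with Lebesgue measure $dV$, and put $J=(1+|z_2|^2+|v|^2)^{-3}$. Then $\FS^2=2\pi^{-2}J\,dV$ on $\PP^2$. On $\CC^2\times\PP^2$ we have
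$$(dd^c\Phi_j)^4_\ac=24\pi^{-4}\det\Hess\Phi_j\,dV,\qquad(\xi+\beta_j)^4\mu_0=24\pi^{-4}\eps_jb_jJ\,dV,$$
where the second formula follows from \eqref{eq:vol}. As explained in \S\ref{subsec:potentials}, the assumed inequality survives both averages. Since $\bar u_j=\bar\varphi_{S_j}$, it becomes
\begin{equation}\label{eq:det4}
\det\Hess\Phi_j\geq c_j\eps_jb_j\,e^{2\phi_j}J.
\end{equation}

\smallskip
\textit{Step 3: restriction to $x_2=0$.}
Consider the psh function
$$\Psi_j=\eps_j|x_1|^2+g_j(z,w-z_1\bar x_1).$$
The matrices $\Hess\Phi_j$ and $\Hess\Psi_j$ are given by the chain rule, in terms of the first derivatives of $g_j$ and the absolutely continuous parts of its second derivatives. By invariance under \eqref{eq:translation}, their determinants depend only on $(z_2,v)$, so we may compute them at $x=0$. There, $\Hess\Psi_j$ is a principal submatrix of $\Hess\Phi_j$, and the remaining diagonal entry is $b_j+|z_2|^2((g_j)_{v\bar v})_\ac$. Fischer's inequality for positive semi-definite matrices and \eqref{eq:det4} give
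$$\det\Hess\Psi_j\geq c_j\eps_j\,e^{2\phi_j}J\cdot\frac{b_j}{b_j+|z_2|^2((g_j)_{v\bar v})_\ac}.$$
By Step 1, the positive measures $(g_j)_{v\bar v}$ tend weakly to $0$. So their absolutely continuous parts tend to $0$ in $L^1_\loc$. Since $b>0$, Fatou's lemma gives
\begin{equation}\label{eq:liminf}
\liminf_{j\to\infty}\ \frac{2}{\pi^2\eps_j}\int_\Omega\det\Hess\Psi_j\,dV\geq c\int_\Omega e^{2\varphi^y}\FS^2
\end{equation}
for every relatively compact open subset $\Omega$ of the torus $(\CC^*)^2$ with coordinates $(z_2,v)$.

\smallskip
\textit{Step 4: the upper bound.}
Write $(\ell+\varphi^y)(1,z_2,v)=\chi(\log|z_2|^2)$, where $\chi$ is convex and non-decreasing. Fix $r>0$, and let $k_0$ be the left derivative of $\chi$ at $-\log r^2$. By Jensen's formula, the measure $\sigma=dd^c\psi$ satisfies
$$\sigma\big(B(y,r)\big)=1-k_0.$$
Let $\Omega$ be relatively compact in $\{|z_2|>1/r\}\times\CC^*$. Take $0<k<k_0$, or $k=0$ if $k_0=0$. In homogeneous coordinates, put
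$$\Psi_j^k(x_1,z_1,z_2,w)=\inf_{\tau>0}\Big(\Psi_j(x_1,z_1,e^{\tau/2}z_2,w)-k\tau\Big).$$
The function $\Psi_j$ depends on $z_2$ only through $|z_2|$, so $\Psi^k_j$ is psh or identically $-\infty$ by Kiselman's minimum principle \cite{Kis78}. The convex functions $g_j$ converge locally uniformly to $\chi$. Hence for large $j$, their slopes in $\log|z_2|^2$ are at least $k$ on $\Omega$, and $\Psi^k_j=\Psi_j$ over $\Omega$. Taking $e^{\tau/2}|z_2|=1$ shows that $\Psi^k_j\le k\log|z_2|^2+O(1)$ locally near $z_2=0$. Therefore $\Psi_j^k-k\log|z_2|^2$ extends to a psh function on $\CC\times(\CC^3\setminus0)$.

Let $Q$ be the quotient of $\CC\times\PP^2$ by the action
$$e\cdot(x_1,[z:w])=(x_1+e,[z:w+z_1\bar e]),\qquad e\in\ZZ[i].$$
As for $P$, the tautological class $\xi_Q$ is nef and $\xi_Q^3=0$. The function $\Psi_j^k-k\log|z_2|^2$ defines a closed positive current on $Q$ in the nef class
$$(1-k)\xi_Q+\eps_j\{dd^c|x_1|^2\},$$
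whose cube is $3(1-k)^2\eps_j/\pi$. Over $\Omega$, this current equals $dd^c\Psi_j$. So \eqref{eq:boucksom} gives
$$\frac{6}{\pi^3}\int_\Omega\det\Hess\Psi_j\,dV\le\frac{3}{\pi}(1-k)^2\eps_j.$$
Comparing with \eqref{eq:liminf}, we obtain
$$c\int_\Omega e^{2\varphi^y}\FS^2\le(1-k)^2.$$
We let $k\to k_0$ and let $\Omega$ exhaust $\{|z_2|>1/r\}\times\CC^*$. This gives \eqref{eq:M}, so $\varphi\in\cM(y,c)$.
\end{proof}

\end{document}
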